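\documentclass[11pt, a4paper]{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\Define}[1]{\textbf{#1}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Similarity of Hilbert Space Operators:\\ the Radjavi--Williams Conjecture and Kaplansky's Test Problems}
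\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An invertible product of two self-adjoint operators is similar to its adjoint. The converse holds for matrices and for normal operators, and Radjavi and Williams conjectured in 1969 that it holds in general. We show that it fails already for trace class perturbations of the identity. The proof rests on a class of triangular operators with normal diagonal whose intertwiners can all be computed, and behave like continuous functions. We use the same operators to answer Kaplansky's three test problems for similarity in the negative. In particular, there are trace class operators $A$ and $B$ that are not similar although $A\oplus A$ and $B\oplus B$ are, and there is an operator $T$ that is similar to $T\oplus T\oplus T$ but not to $T\oplus T$.
\end{abstract}

\section{Introduction}

Two bounded operators $A$ and $B$ on complex Hilbert spaces are \Define{similar}, written $A\sim B$, when $XA=BX$ for some bounded invertible $X$. If $a$ and $b$ are self-adjoint, then the identity $(ab)a=a(ba)$ says that $a$ intertwines the product $ab$ with its adjoint. It follows that an invertible product of two self-adjoint operators is similar to its adjoint.

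Radjavi and Williams~\cite{RW} conjectured the converse: every invertible $T$ with $T\sim T^*$ is a product of two self-adjoint operators (see also the survey~\cite{Wu}). This is true for matrices and for normal operators~\cite{RW}. An equivalent formulation is that a similarity $S$ between $T$ and $T^*$ can always be replaced by a self-adjoint one. In that form the question reappeared in mathematical physics, where it asks whether weakly pseudo-Hermitian operators are pseudo-Hermitian~\cite{Solombrino}. Mostafazadeh~\cite{Mostafazadeh} showed that the answer is yes when the spectrum of $S^{-1}S^*$ misses a point of the unit circle.

A second group of questions about similarity goes back to Kaplansky~\cite{Kaplansky}, who proposed three \Define{test problems} that a satisfactory structure theory should be able to answer. He stated them for abelian groups. For operators they read as follows.
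\begin{enumerate}[label=(\Roman*)]
\item If each of $A$ and $B$ is similar to a direct summand of the other, is $A\sim B$?
\item If $A\oplus A\sim B\oplus B$, is $A\sim B$?
\item If $F\oplus A\sim F\oplus B$ and $F$ is suitably small, is $A\sim B$?
\end{enumerate}
With unitary equivalence in place of similarity, Kadison and Singer~\cite{KS} answered all three positively in 1957, the third under a finiteness condition on the commutant. For quasisimilarity there are positive results for operators of class $C_0$~\cite{Bercovici} and for bitriangular operators~\cite{DH}. For similarity itself, positive answers are known in special classes, such as the Cowen--Douglas operators~\cite{JGJ}. The work closest to ours is that of Marcoux, Radjavi, Troscheit and Zhang~\cite{MRTZ}. They obtain the conclusion of (II) for compact operators from the stronger hypothesis that certain square roots of $A\oplus A$ and $B\oplus B$ are similar.

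To the best of our knowledge, the Radjavi--Williams conjecture and the test problems for similarity have remained open in general. We give counterexamples to all of them. Write $T^{(n)}$ for the direct sum of $n$ copies of $T$.

\begin{theorem*}
The following operators exist on separable Hilbert spaces.
\begin{enumerate}[label=\alph*)]
\item A trace class operator $C$ such that $1+C$ is invertible and similar to its adjoint, but is not a product of two self-adjoint operators.
\item Trace class operators $A$ and $B$ such that $A^{(k)}\sim B^{(k)}$ if and only if $k$ is even.
\item Trace class operators $F$, $A$ and $B$ such that $F\oplus A\sim F\oplus B$ and $A\not\sim B$, where the commutant of $F$ is commutative.
\item For each $k\geq 1$, an operator $T$ such that for $m,n\geq 1$ we have $T^{(m)}\sim T^{(n)}$ if and only if $m\equiv n \pmod k$.
\end{enumerate}
Given $\varepsilon>0$, the examples in a), b) and c) can be chosen so that the similarities are within distance $\varepsilon$ of a unitary.
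\end{theorem*}

The last sentence shows that the positive results for unitary equivalence do not extend to similarities that are close to unitary.

One step of our proof resembles the argument with which van de Wetering~\cite[Section~3]{vdW} characterises operator commutativity in JB-algebras, and which Gudder and Nagy~\cite{GN} had used for Hilbert space effects. When $ab$ is normal, the Fuglede--Putnam--Rosenblum theorem applies to $(ab)a=a(ba)$, so that this single relation yields many others. We apply this theorem to the normal diagonal of an operator
\[
\begin{pmatrix} i\Delta & D\\ 0 & -i\Delta\end{pmatrix},\qquad \Delta\geq 0 .
\]
It reduces every intertwiner to a pair of functions on the spectrum of $\Delta$. One equation is left over, in the upper right corner. It involves a Jordan product with $\Delta$, and it forces these functions to vary slowly along the non-zero entries of $D$. We are free to choose $D$, and so we can build in topological obstructions. For a) the obstruction is that a continuous path from $z$ to $-z$ can avoid zero in $\C$, but not in $\R$.

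As an application of the same computation we obtain b), c) and d), by transferring vector bundles and C$^*$-algebras to single operators. The patterns followed here are classical. Vector bundles were used by Swan~\cite{Swan} to produce modules without cancellation. Corner~\cite{Corner} treated the test problems for groups by prescribing endomorphism rings, and Gowers and Maurey~\cite{GM} used Cuntz algebras and $K$-theory to prove the analogue of d) for Banach spaces. Topological obstructions to dimension-free matrix estimates are familiar from almost commuting matrices~\cite{EL}. Our contribution is the realisation of these obstructions by one Hilbert space operator.

\section{Preliminaries}

All Hilbert spaces are complex and separable, and all operators are bounded. We write $[x,y]:=xy-yx$.

\subsection{Similarity}

\begin{definition}
An \Define{intertwiner} from $A$ to $B$ is an operator $X$ with $XA=BX$. An invertible intertwiner is called a \Define{similarity}. The \Define{commutant} $\{A\}'$ is the algebra of intertwiners from $A$ to itself.
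\end{definition}

\begin{lemma}\label{lem:factor}
An invertible operator $T$ is a product of two self-adjoint operators if and only if there is a self-adjoint similarity from $T$ to $T^*$.
\end{lemma}
\begin{proof}
Suppose $T=ab$ with $a$ and $b$ self-adjoint. Then $b$ is bounded below and self-adjoint, hence invertible, and $bT=bab=T^*b$. Conversely, if $S$ is a self-adjoint similarity from $T$ to $T^*$, then $ST$ is self-adjoint and $T=S^{-1}(ST)$.
\end{proof}

The next two lemmas are standard tools for assembling operators from blocks.

\begin{lemma}\label{lem:schur}
Let $(Y_{st})$ be a matrix of operators of norm at most $c$, with at most $r$ non-zero entries in each row and each column. Then it defines an operator $Y$ with $\norm{Y}\leq rc$.
\end{lemma}
\begin{proof}
Summing over the pairs $(s,t)$ with $Y_{st}\neq 0$ and using the Cauchy--Schwarz inequality, we get $\abs{\langle Y\xi,\eta\rangle}\leq c\sum\norm{\xi_t}\norm{\eta_s}\leq rc\norm{\xi}\norm{\eta}$.
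\end{proof}

\begin{lemma}\label{lem:sums}
For $n\geq n_0$, let $A_n$ and $B_n$ be operators on finite-dimensional spaces whose eigenvalues have modulus in $(1/n,2/n]$. Let $c_n>0$ satisfy $c_{n+1}\leq c_n/2$, and suppose that $A=\bigoplus_n c_nA_n$ and $B=\bigoplus_n c_nB_n$ are bounded. Then every intertwiner from $A$ to $B$ has the form $\bigoplus_n X_n$, where $X_n$ is an intertwiner from $A_n$ to $B_n$.

In particular, $A\sim B$ if and only if there are similarities $X_n$ from $A_n$ to $B_n$ for which $\norm{X_n}$ and $\norm{X_n^{-1}}$ are bounded in $n$.
\end{lemma}
\begin{proof}
Let $X$ be an intertwiner, with blocks $X_{nl}$, and let $n\neq l$. Then $X_{nl}(c_lA_l)=(c_nB_n)X_{nl}$. If $\chi$ is the characteristic polynomial of $c_lA_l$, this gives $\chi(c_nB_n)X_{nl}=0$. The intervals $(c_n/n,2c_n/n]$ are pairwise disjoint, so $\chi(c_nB_n)$ is invertible and $X_{nl}=0$.
\end{proof}

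\subsection{Normal operators}

\begin{theorem}[Fuglede--Putnam--Rosenblum, see~\cite{Putnam}]\label{thm:FPR}
Let $N$ and $N'$ be normal operators and suppose that $XN=N'X$. Then $XN^*=N'^*X$. Consequently $Xg(N)=g(N')X$ for every bounded Borel function $g$ on $\C$.
\end{theorem}

This theorem is the reason that the conjecture holds for normal operators. The following proposition is known, and we include the proof because it shows what a counterexample has to prevent.

\begin{proposition}\label{prop:unitary}
If $T$ is unitarily equivalent to $T^*$, then $T$ is a product of two self-adjoint operators. This applies in particular when $T$ is normal and $T\sim T^*$.
\end{proposition}
\begin{proof}
Let $U$ be a unitary with $UT=T^*U$. Taking adjoints and rearranging gives $UT^*=TU$, so $U^2$ commutes with $T$. Choose a Borel function $g$ on the unit circle with $g(z)^2=\bar z$. By Theorem~\ref{thm:FPR} the unitary $g(U^2)$ commutes with $T$. Hence $S:=Ug(U^2)$ is a unitary with $S^2=1$ and $ST=T^*S$. So $S$ and $ST$ are self-adjoint, and $T=S(ST)$. For the last claim, similar normal operators are unitarily equivalent~\cite{Putnam}.
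\end{proof}

Note that $g$ cannot be chosen continuous. We will therefore look for operators that do not admit discontinuous intertwiners.

\subsection{Vector bundles}

\begin{definition}
Let $M\subseteq\R^\ell$ be compact. A \Define{Lipschitz projection} on $M$ is a Lipschitz map $p$ from $M$ to the orthogonal projections on some $\C^k$. Its \Define{bundle} is the complex vector bundle over $M$ with fibres $\ran p(z)$. We write $p\approx q$ when there is a matrix-valued Lipschitz map $u$ on $M$ with $u^*u=p$ and $uu^*=q$. The constant identity matrix of size $k$ is denoted by $1_k$.
\end{definition}

We need two well-known examples.

\begin{example}\label{ex:RP2}
Let $M=\{zz^{\mathsf T}~;~z\in S^2\}\subseteq\R^9$ be the real projective plane, and let $p(zz^{\mathsf T}):=zz^{\mathsf T}$, acting on $\C^3$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and put
\[
u(zz^{\mathsf T}):=(z_1\sigma_1+z_2\sigma_2+z_3\sigma_3)\otimes z^{\mathsf T}.
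\]
This is linear in the entries of $zz^{\mathsf T}$, so it is well defined and Lipschitz. The first tensor factor is a self-adjoint unitary, so $u^*u=1_2\otimes p$ and $uu^*=1_2$. Hence $p\oplus p\approx 1_2$.

For odd $k$ the sum of $k$ copies of the bundle of $p$ is not trivial. Indeed, a trivialisation consists of invertible maps $g(zz^{\mathsf T}):\C^k\otimes\C z\to\C^k$ that depend continuously on $zz^{\mathsf T}$. The determinant of $\xi\mapsto g(zz^{\mathsf T})(\xi\otimes z)$ would then be a continuous odd function $S^2\to\C$ without zeros, contradicting the Borsuk--Ulam theorem.
\end{example}

\begin{example}\label{ex:S5}
Let $M=S^5\subseteq\C^3$ and $p(z):=1_3-zz^*$. The $3\times 4$ matrix $u(z):=\begin{pmatrix}p(z)& z\end{pmatrix}$ shows that $p\oplus 1_1\approx 1_3$. The tangent space of $S^5$ at $z$ is $\R iz\oplus\ran p(z)$. As $S^5$ is not parallelisable~\cite{BM}, the bundle of $p$ is not trivial.
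\end{example}

\subsection{C$^*$-algebras}

The following two results are only needed for part d) of the main theorem. The first is Hadwin's asymptotic double commutant theorem.

\begin{theorem}[{\cite{Hadwin}}]\label{thm:hadwin}
Let $\fA\subseteq B(K)$ be a separable C$^*$-algebra containing the identity, and let $y\in B(K)$. Suppose that $\norm{[y,e_n]}\to 0$ for every bounded sequence $(e_n)$ in $B(K)$ that satisfies $\norm{[a,e_n]}\to 0$ for all $a\in\fA$. Then $y\in\fA$.
\end{theorem}

For $k\geq 1$, the \Define{Cuntz algebra} $\mathcal{O}_{k+1}$ is the unital C$^*$-algebra generated by isometries $v_0,\dots,v_k$ with $\sum_j v_jv_j^*=1$.

\begin{theorem}[{\cite{Cuntz}}]\label{thm:cuntz}
The group $K_0(\mathcal{O}_{k+1})$ is isomorphic to $\Z/k\Z$, and is generated by the class of the unit.
\end{theorem}

\section{Main results}

We first introduce our operators and determine all intertwiners between them. We then choose the corner $D$ so that self-adjoint intertwiners with the adjoint are badly conditioned. A direct sum of the resulting matrices disproves the Radjavi--Williams conjecture.

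\begin{definition}
Let $I$ be a countable set and let $(\delta_s)_{s\in I}$ be a bounded family of \emph{distinct} strictly positive numbers, called the \Define{weights}. Given Hilbert spaces $K_s$, put $K:=\bigoplus_s K_s$ and $\Delta:=\bigoplus_s\delta_s 1_{K_s}$. For $D\in B(K)$ we define
\[
R(D):=\begin{pmatrix} i\Delta & D\\ 0&-i\Delta\end{pmatrix}\in B(K\oplus K).
\]
We write $D_{st}:K_t\to K_s$ for the matrix entries of $D$.
\end{definition}

In the next two statements, $K'=\bigoplus_s K'_s$, $\Delta'$ and $D'\in B(K')$ are a second set of such data, with the same index set and the same weights.

\begin{proposition}\label{prop:intertwiners}
An operator $X:K\oplus K\to K'\oplus K'$ is an intertwiner from $R(D)$ to $R(D')$ if and only if
\[
X=\begin{pmatrix}\bigoplus_s x_s^+ & Y\\ 0&\bigoplus_s x_s^-\end{pmatrix}
\]
for operators $x_s^\pm:K_s\to K_s'$ and $Y:K\to K'$ that satisfy
\begin{equation}\label{eq:corner}
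x_s^+D_{st}-D'_{st}x_t^-=i(\delta_s+\delta_t)Y_{st}\qquad\text{for all } s,t\in I.
\end{equation}
\end{proposition}
\begin{proof}
Write $X=\left(\begin{smallmatrix}X_+&Y\\ Z&X_-\end{smallmatrix}\right)$. The equation $XR(D)=R(D')X$ becomes
\[
\begin{pmatrix} iX_+\Delta & X_+D-iY\Delta\\ iZ\Delta & ZD-iX_-\Delta\end{pmatrix}
=
\begin{pmatrix} i\Delta'X_++D'Z & i\Delta'Y+D'X_-\\ -i\Delta'Z & -i\Delta'X_-\end{pmatrix}.
\]
Suppose it holds. The lower left corner says that $Z$ is an intertwiner between the normal operators $i\Delta$ and $-i\Delta'$. Let $g$ be the indicator function of the open upper half-plane. Then $g(i\Delta)=1$ and $g(-i\Delta')=0$, so Theorem~\ref{thm:FPR} gives $Z=0$.

The diagonal corners now read $X_\pm\Delta=\Delta'X_\pm$. Applying Theorem~\ref{thm:FPR} to the indicator function of $\{\delta_s\}$ shows that $X_\pm$ maps $K_s$ into $K_s'$, so $X_\pm=\bigoplus_s x_s^\pm$. The last corner is
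\[
X_+D-D'X_-=i(\Delta'Y+Y\Delta),
\]
and its matrix entries are the equations~\eqref{eq:corner}. The converse follows from the same matrix identity.
\end{proof}

We call the family $(x_s^\pm)_{s\in I}$ the \Define{symbol} of $X$.

\begin{corollary}\label{cor:symbol}
Let $X$ be an intertwiner from $R(D)$ to $R(D')$ with symbol $(x_s^\pm)$.
\begin{enumerate}[label=\alph*)]
\item $X$ is determined by its symbol, and $\norm{x_s^\pm}\leq\norm{X}$. Taking symbols respects linear combinations and composition.
\item If $X$ is invertible, then so is each $x_s^\pm$, and $\norm{(x_s^\pm)^{-1}}\leq\norm{X^{-1}}$.
\item $\norm{x_s^+D_{st}-D'_{st}x_t^-}\leq(\delta_s+\delta_t)\norm{X}$ for all $s,t\in I$.
\end{enumerate}
Conversely, let $x_s:K_s\to K_s'$ be a bounded family and put $E_{st}:=x_sD_{st}-D'_{st}x_t$. Suppose that $(E_{st})$ has at most $r$ non-zero entries in each row and each column, and that $\norm{E_{st}}\leq c(\delta_s+\delta_t)$.
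\begin{enumerate}[label=\alph*), start=4]
\item There is an intertwiner $X$ from $R(D)$ to $R(D')$ with $x_s^+=x_s^-=x_s$. If every $x_s$ is unitary, then $X$ is a similarity within distance $rc$ of a unitary, and $\norm{X},\norm{X^{-1}}\leq 1+rc$.
\end{enumerate}
\end{corollary}
\begin{proof}
Points a) and c) follow from the triangular form and Eq.~\eqref{eq:corner}, which determines $Y$. For b), apply a) to $X$ and to the intertwiner $X^{-1}$.

For d), set $Y_{st}:=-iE_{st}/(\delta_s+\delta_t)$. Then $\norm{Y}\leq rc$ by Lemma~\ref{lem:schur}, and Eq.~\eqref{eq:corner} holds. If $U:=\bigoplus_s x_s$ is unitary, then
\[
X=\begin{pmatrix}U&Y\\0&U\end{pmatrix}
\quad\text{has inverse}\quad
\begin{pmatrix}U^*&-U^*YU^*\\0&U^*\end{pmatrix},
\]
which gives the estimates.
\end{proof}

We now let $D$ describe a long cycle with one change of sign.

\begin{proposition}\label{prop:matrices}
For every $n\geq 2$ there is a matrix $R_n$, whose eigenvalues have modulus in $(1/n,2/n]$, with the following properties.
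\begin{enumerate}[label=\alph*)]
\item There is a similarity $S_n$ from $R_n$ to $R_n^*$ that is within distance $\pi/n$ of a unitary, with $\norm{S_n},\norm{S_n^{-1}}\leq 1+\pi/n$.
\item Every self-adjoint similarity $S$ from $R_n$ to $R_n^*$ satisfies $\norm{S}\norm{S^{-1}}\geq n/3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $m:=n^2$, $I:=\{1,\dots,m\}$ and $K_j:=\C$, and choose distinct weights in $(1/n,2/n]$. Then $2/n\leq\delta_j+\delta_k\leq 4/n$ for all $j$ and $k$. Let $D$ be the real $m\times m$ matrix whose non-zero entries are
\[
D_{jj}=1,\qquad D_{j,j+1}=D_{j+1,j}=1\quad(j<m),\qquad D_{m1}=1,\qquad D_{1m}=-1 .
\]
Put $R_n:=R(D)$. Its eigenvalues are the numbers $\pm i\delta_j$.

Let $J:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on $K\oplus K$. Then $JR(D)^*J=R(D^*)$. So $S$ is an intertwiner from $R_n$ to $R_n^*$ if and only if $JS$ is an intertwiner from $R(D)$ to $R(D^*)$.

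For a), take $x_j:=e^{i\pi j/m}$ and $E_{jk}:=x_jD_{jk}-D_{kj}x_k$. The only non-zero entries are
\[
E_{j,j+1}=-E_{j+1,j}=x_j-x_{j+1}\qquad\text{and}\qquad E_{m1}=-E_{1m}=x_m+x_1=e^{i\pi/m}-1 .
\]
Each has modulus at most $\pi/m=\pi/n^2$. Hence Corollary~\ref{cor:symbol}.d) applies with $r=2$ and $c=\pi/(2n)$. If $X$ is the similarity it provides, then $S_n:=JX$ is as required.

For b), let $(x_j^\pm)$ be the symbol of $JS$, so that
\[
S=\begin{pmatrix}0&\bigoplus_j x_j^-\\ \bigoplus_j x_j^+&Y\end{pmatrix}.
\]
Write $z_j:=x_j^+$. As $S$ is self-adjoint, $x_j^-=\bar z_j$. Put $\eta:=2\norm{S}/n$. Corollary~\ref{cor:symbol}.c), applied to the pairs $(j,j)$, $(j,j+1)$ and $(m,1)$, gives
\[
\abs{z_j-\bar z_j}\leq 2\eta,\qquad \abs{z_j-\bar z_{j+1}}\leq 2\eta,\qquad \abs{z_m+\bar z_1}\leq 2\eta .
\]
By the first inequality, $\abs{\im z_j}\leq\eta$ for all $j$. By the other two, consecutive terms of the real sequence
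\[
\re z_1,\ \re z_2,\ \dots,\ \re z_m,\ -\re z_1
\]
differ by at most $2\eta$. Its last term is minus its first, so $0$ lies between two consecutive terms. Hence $\abs{\re z_j}\leq\eta$ for some $j$. For this $j$, Corollary~\ref{cor:symbol}.b) gives
\[
\norm{S^{-1}}^{-1}\leq\abs{z_j}\leq\sqrt2\,\eta\leq 3\norm{S}/n. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:RW}
Let $0<\varepsilon<1$. There is an operator $C$ of trace norm less than $\varepsilon$ such that the invertible operator $T:=1+C$ has the following properties.
\begin{enumerate}[label=\alph*)]
\item There is a similarity from $T$ to $T^*$ within distance $\varepsilon$ of a unitary.
\item There is no self-adjoint similarity from $T$ to $T^*$.
\item $T$ is not a product of two self-adjoint operators.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $n_0>\pi/\varepsilon$. Choose $c_n>0$ with $c_{n+1}\leq c_n/2$, so small that
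\[
C:=\bigoplus_{n\geq n_0}c_nR_n
\]
has trace norm less than $\varepsilon$. The intertwiners from $T$ to $T^*$ are exactly the intertwiners from $C$ to $C^*$. So $\bigoplus_n S_n$ proves a).

Suppose $S$ is a self-adjoint similarity from $C$ to $C^*$. By Lemma~\ref{lem:sums} it is a direct sum of self-adjoint similarities from $R_n$ to $R_n^*$. Proposition~\ref{prop:matrices}.b) then gives $\norm{S}\norm{S^{-1}}\geq n/3$ for every $n\geq n_0$, which is impossible. This proves b), and c) follows from Lemma~\ref{lem:factor}.
\end{proof}

\begin{remark}
By Proposition~\ref{prop:unitary}, the similarity in a) cannot be unitary. In the terminology of~\cite{Solombrino,Mostafazadeh}, and with metric operators required to be bounded and boundedly invertible, $T$ is weakly pseudo-Hermitian but not pseudo-Hermitian.
\end{remark}

\section{The test problems}

The cycle in Proposition~\ref{prop:matrices} is a discrete circle. Replacing it by a fine net in another compact space lets operators detect vector bundles.

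\begin{theorem}\label{thm:bundles}
Let $M\subseteq\R^\ell$ be compact and let $n_0\geq 1$. One can assign a trace class operator $A_p$ to each Lipschitz projection $p$ on $M$ so that the following hold.
\begin{enumerate}[label=\alph*)]
\item $A_{p\oplus q}$ is unitarily equivalent to $A_p\oplus A_q$.
\item If $p\approx q$ by means of an $L$-Lipschitz map $u$, then there is a similarity from $A_p$ to $A_q$ within distance $5^\ell L/n_0$ of a unitary.
\item If $A_p\sim A_q$, then the bundles of $p$ and $q$ are isomorphic.
\item If $p$ has constant rank one, then $\{A_p\}'$ is commutative.
\end{enumerate}
\end{theorem}
\begin{proof}
We first make some choices that do not depend on $p$. For $n\geq n_0$ put $h_n:=1/n^2$, and let $I_n\subseteq M$ be a maximal set of points at mutual distance at least $h_n$. This set is finite, and every point of $M$ is at distance less than $h_n$ from it. The open balls of radius $h_n/2$ around its points are disjoint. Comparing volumes, we see that each $s\in I_n$ has at most $5^\ell$ points $t\in I_n$ with $\abs{s-t}\leq 2h_n$. We call these points, which include $s$, the \emph{neighbours} of $s$. Choose distinct weights $(\delta_s)_{s\in I_n}$ in $(1/n,2/n]$, and choose $c_n>0$ with $c_{n+1}\leq c_n/2$ and $\sum_n c_n\abs{I_n}<\infty$.

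Given $p$, let $K_s:=\ran p(s)$ for $s\in I_n$. Define $D^{p,n}$ by
\[
D^{p,n}_{st}:=\begin{cases}p(s)|_{K_t}&\text{if $s$ and $t$ are neighbours,}\\ 0&\text{otherwise,}\end{cases}
\qquad\text{and put}\qquad
A_p:=\bigoplus_{n\geq n_0}c_nR(D^{p,n}).
\]
By Lemma~\ref{lem:schur} we have $\norm{R(D^{p,n})}\leq 2+5^\ell$. If $p$ acts on $\C^k$, then $R(D^{p,n})$ acts on a space of dimension at most $2k\abs{I_n}$. Hence $A_p$ is of trace class.

Point a) holds by construction. For d), each $R(D^{p,n})$ has only simple eigenvalues, so its commutant is commutative. Lemma~\ref{lem:sums} then gives the same for $A_p$.

For b), fix $n$ and let $x_s$ be the unitary $u(s):\ran p(s)\to\ran q(s)$. Since $u(s)p(s)=u(s)=q(s)u(s)$, for neighbours $s$ and $t$ we get
\[
x_sD^{p,n}_{st}-D^{q,n}_{st}x_t=q(s)\bigl(u(s)-u(t)\bigr)|_{K_t}.
\]
This has norm at most $2L/n^2\leq(L/n)(\delta_s+\delta_t)$. For all other pairs the left-hand side is zero. So Corollary~\ref{cor:symbol}.d) applies with $r=5^\ell$ and $c=L/n$, and the direct sum of the resulting similarities proves b).

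It remains to prove c). Let $L$ be a Lipschitz constant for both $p$ and $q$. By Lemma~\ref{lem:sums} there are a constant $\kappa$ and similarities $X_n$ from $R(D^{p,n})$ to $R(D^{q,n})$ with $\norm{X_n},\norm{X_n^{-1}}\leq\kappa$. Fix $n$ so large that, writing $h:=h_n$ and $\eta:=4\kappa/n+4\kappa Lh$, we have
\begin{equation}\label{eq:large-n}
\frac{1-Lh}{\kappa}>2\eta+\kappa Lh .
\end{equation}
Let $(x_s^\pm)$ be the symbol of $X_n$. We extend these maps by zero to matrices satisfying $x_s^\pm=q(s)x_s^\pm p(s)$. For neighbours $s$ and $t$, Corollary~\ref{cor:symbol}.c) gives $\norm{x_s^+p(t)-q(s)x_t^-}\leq 4\kappa/n$. Therefore
\[
\norm{x_s^+-x_t^-}\leq\norm{x_s^+(p(s)-p(t))}+\frac{4\kappa}{n}+\norm{(q(s)-q(t))x_t^-}\leq\eta .
\]
Using this for the pairs $(s,t)$ and $(t,t)$, we obtain $\norm{x_s^+-x_t^+}\leq 2\eta$.

We now interpolate. For $z\in M$ put
\[
\varphi_t(z):=\max(h-\abs{z-t},0),\qquad
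f(z):=\frac{\sum_{t\in I_n}\varphi_t(z)\,x_t^+}{\sum_{t\in I_n}\varphi_t(z)} .
\]
The denominator never vanishes, so $f$ is continuous. Given $z$, choose $s\in I_n$ with $\abs{z-s}<h$. Every $t$ with $\varphi_t(z)>0$ is a neighbour of $s$, so $\norm{f(z)-x_s^+}\leq 2\eta$. As $x_s^+=q(s)x_s^+$, it follows that
\[
\norm{q(z)f(z)-x_s^+}\leq 2\eta+\kappa Lh .
\]
On the other hand, for a unit vector $\xi\in\ran p(z)$, Corollary~\ref{cor:symbol}.b) gives
\[
\norm{x_s^+\xi}\geq\frac{\norm{p(s)\xi}}{\kappa}\geq\frac{1-Lh}{\kappa}.
\]
By~\eqref{eq:large-n}, the map $q(z)f(z):\ran p(z)\to\ran q(z)$ is therefore injective.

Inequality~\eqref{eq:large-n} also implies $Lh<1$, and projections at distance less than $1$ have equal rank. So $p(z)$ has the rank of $p(s)$, and $q(z)$ has the rank of $q(s)$. These two ranks agree because $x_s^+$ maps $\ran p(s)$ bijectively onto $\ran q(s)$. Hence $z\mapsto q(z)f(z)$ is an isomorphism of bundles.
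\end{proof}

This settles the second and third test problems.

\begin{corollary}\label{cor:second}
There are trace class operators $A$ and $B$ such that $A^{(k)}\sim B^{(k)}$ if and only if $k$ is even.
\end{corollary}
\begin{proof}
Take $M$ and $p$ from Example~\ref{ex:RP2}, and let $A:=A_p$ and $B:=A_{1_1}$. Since $p\oplus p\approx 1_2$, points a) and b) of Theorem~\ref{thm:bundles} give $A\oplus A\sim B\oplus B$. This deals with even $k$. For odd $k$, a similarity between $A^{(k)}$ and $B^{(k)}$ would, by a) and c), trivialise the sum of $k$ copies of the bundle of $p$. We saw that this is impossible.
\end{proof}

\begin{corollary}\label{cor:third}
There are trace class operators $F$, $A$ and $B$, with $\{F\}'$ commutative, such that $F\oplus A\sim F\oplus B$ and $A\not\sim B$.
\end{corollary}
\begin{proof}
Take $M$ and $p$ from Example~\ref{ex:S5}, and let $F:=A_{1_1}$, $A:=A_p$ and $B:=A_{1_2}$. We have $p\oplus 1_1\approx 1_3$, while the bundle of $p$ is not trivial. All three claims now follow from Theorem~\ref{thm:bundles}.
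\end{proof}

In both corollaries, choosing $n_0$ large makes the similarities as close to unitary as we like.

For the first test problem we use infinite-dimensional spaces $K_s$, arranged along a half-line so that every symbol converges in norm. The next lemma lets us prescribe the algebra in which the limit lies.

\begin{lemma}\label{lem:sequence}
Let $\fA$ be a separable unital C$^*$-algebra with a dense sequence $a_1,a_2,\dots$. Then $\fA$ can be represented faithfully and unitally on a Hilbert space $H$ on which there are contractions $d_1,d_2,\dots$ such that:
\begin{enumerate}[label=\alph*)]
\item $\norm{[a_i,d_n]}\leq 2^{-n}$ whenever $n\geq 3i$;
\item every $x\in B(H)$ with $\norm{[x,d_n]}\to 0$ belongs to $\fA$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with a faithful unital representation $\fA\subseteq B(H_0)$ on a separable space. For $j\geq 1$ let
\[
W_j:=\{w\in B(H_0)~;~\norm{w}\leq 1\text{ and }\norm{[a_i,w]}\leq 8^{-j}\text{ for all } i\leq j\}.
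\]
The unit ball of $B(H_0)$ is separable and metrisable in the strong operator topology. So $W_j$ contains a strongly dense sequence $(w_{jl})_{l\geq 1}$. Let $H:=H_0\otimes\ell^2$, identify $\fA$ with $\fA\otimes 1$, and let $V$ be the unilateral shift on $\ell^2$. Define
\[
d_{3j-2}:=1\otimes V,\qquad d_{3j-1}:=1\otimes V^*,\qquad d_{3j}:=\bigoplus_l w_{jl}.
\]
Point a) is immediate.

For b), suppose that $\norm{[x,d_n]}\to 0$. The operators $1\otimes V$ and $1\otimes V^*$ occur infinitely often in the sequence, so $x$ commutes with both. Since $V$ is irreducible, $x=y\otimes 1$ for some $y\in B(H_0)$. The function $w\mapsto\norm{[y,w]}$ is strongly lower semicontinuous, and hence
\[
\gamma_j:=\sup_{w\in W_j}\norm{[y,w]}=\sup_l\norm{[y,w_{jl}]}=\norm{[x,d_{3j}]}\longrightarrow 0 .
\]
Let $(e_n)$ be a bounded sequence in $B(H_0)$ with $\norm{[a,e_n]}\to 0$ for all $a\in\fA$. After rescaling we may assume that $\norm{e_n}\leq 1$. For each $j$ we have $e_n\in W_j$ for all large $n$, so $\limsup_n\norm{[y,e_n]}\leq\gamma_j$. Thus $\norm{[y,e_n]}\to 0$, and $y\in\fA$ by Theorem~\ref{thm:hadwin}.
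\end{proof}

\begin{theorem}\label{thm:realise}
Let $\fA$ be a separable unital C$^*$-algebra, and let $\fA_0$ be the unital subalgebra algebraically generated by a countable subset of $\fA$. Then there are an operator $T$ and unital algebra homomorphisms
\[
\fA_0\xrightarrow{\ \iota\ }\{T\}'\xrightarrow{\ \rho\ }\fA
\]
whose composition is the inclusion.
\end{theorem}
\begin{proof}
Extend the generators of $\fA_0$ to a dense sequence in $\fA$, and take $H$ and $(d_n)$ from Lemma~\ref{lem:sequence}. Let $I:=\{1,2,\dots\}$, $K_n:=H$ and $\delta_n:=2^{-n}$. Let $D$ be the tridiagonal operator with
\[
D_{nn}=D_{n,n+1}=1,\qquad D_{n+1,n}=d_n,
\]
and put $T:=R(D)$.

Let $X\in\{T\}'$ have symbol $(x_n^\pm)$. By Corollary~\ref{cor:symbol}.c), each of
\[
\norm{x_n^+-x_n^-},\qquad\norm{x_n^+-x_{n+1}^-},\qquad\norm{x_{n+1}^+d_n-d_nx_n^-}
\]
is at most $2^{1-n}\norm{X}$. The first two estimates show that the sequence $x_1^-,x_1^+,x_2^-,x_2^+,\dots$ converges in norm. Call its limit $\rho(X)$. As the $d_n$ are contractions, the third estimate gives $\norm{[\rho(X),d_n]}\to 0$. Hence $\rho(X)\in\fA$ by Lemma~\ref{lem:sequence}.b). The map $\rho$ is a unital homomorphism by Corollary~\ref{cor:symbol}.a).

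Now let $a\in\fA_0$. By Lemma~\ref{lem:sequence}.a) and the Leibniz rule, there is a constant $c$, depending on $a$, such that $\norm{[a,d_n]}\leq c2^{-n}$ for all $n$. For the constant family $x_n:=a$, the only entries $E_{st}$ that can be non-zero are $E_{n+1,n}=[a,d_n]$. So Corollary~\ref{cor:symbol}.d) provides $\iota(a)\in\{T\}'$ with constant symbol $a$. An intertwiner is determined by its symbol, so $\iota$ is a unital homomorphism. By construction $\rho(\iota(a))=a$.
\end{proof}

\begin{corollary}\label{cor:cuntz}
For each $k\geq 1$ there is an operator $T$ such that, for $m,n\geq 1$, we have $T^{(m)}\sim T^{(n)}$ if and only if $m\equiv n\pmod k$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:realise} to $\fA=\mathcal{O}_{k+1}$, with $\fA_0$ generated by the $v_j$ and $v_j^*$. A similarity from $T^{(m)}$ to $T^{(n)}$ is the same thing as an $n\times m$ matrix over $\{T\}'$ that has a two-sided inverse over $\{T\}'$.

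The row $(v_0,\dots,v_k)$ is invertible over $\fA_0$, with its adjoint as inverse. Applying $\iota$ gives $T^{(k+1)}\sim T$. Hence $T^{(n+k)}\sim T^{(n)}$ for all $n\geq 1$.

Conversely, suppose $T^{(m)}\sim T^{(n)}$. Applying $\rho$ gives an invertible $n\times m$ matrix over $\mathcal{O}_{k+1}$. So $m[1]=n[1]$ in $K_0(\mathcal{O}_{k+1})$, and $m\equiv n\pmod k$ by Theorem~\ref{thm:cuntz}.
\end{proof}

\begin{corollary}\label{cor:first}
There are operators $A$ and $B$ that are not similar, although each is similar to an orthogonal direct summand of the other.
\end{corollary}
\begin{proof}
Take $k=2$ in Corollary~\ref{cor:cuntz}, and let $A:=T^{(3)}$ and $B:=T^{(2)}$. Then $B$ is a summand of $A$, and $A$ is similar to the summand $T$ of $B$. As $3\not\equiv 2\pmod 2$, we have $A\not\sim B$.
\end{proof}

\begin{remark}
The operators in Corollary~\ref{cor:first} have non-zero eigenvalues of infinite multiplicity, so they are not compact. We do not know whether the first test problem, like the other two, has a compact counterexample.
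\end{remark}

\end{document}
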